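\documentclass[a4paper,11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb,amsfonts,amsmath,amsthm}
\usepackage{enumerate}
\usepackage[top=1.2in,bottom=1.4in,left=1.4in,right=1.4in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\SHI}{\mathrm{SHI}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Ad}{\mathrm{Ad}}

\title{Entropy of mapping classes on character varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every pseudo-Anosov mapping class of a closed surface of genus $g\geqslant 3$ acts with positive topological entropy on the character variety $X(\pi_1\Sigma_g,\SU_2)$. More precisely, the entropy of any mapping class of dilatation $\lambda$ lies between $\log\lambda$ and $(3g-3)\log\lambda$.
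\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma_g$ be the closed oriented surface of genus $g\geqslant 2$. Its mapping class group $\Mod(\Sigma_g)$ acts on the compact space $X(\pi_1\Sigma_g,\SU_2)$ of conjugacy classes of representations of $\pi_1\Sigma_g$ in $\SU_2$. This action is ergodic, by a theorem of Goldman~\cite{Goldman97}, and Previte and Xia~\cite{PreviteXia} showed that its dense orbits are those of the representations with dense image.

Goldman~\cite{Goldman06} asked what happens for smaller subgroups, down to the group generated by one pseudo-Anosov class. For large subgroups there are good answers. The Johnson subgroup is ergodic (Funar and March\'e~\cite{FunarMarche}, see also Bouilly~\cite{Bouilly}), and March\'e and Wolff~\cite{MarcheWolff} proved that almost every orbit of a non-central normal subgroup is dense. All these proofs rest on Dehn twists, whose action is integrable. They give no information on a single pseudo-Anosov class. To our knowledge, it was not known whether such a class always has positive topological entropy.

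The one-holed torus shows that this cannot be taken for granted. There, pseudo-Anosov classes may have elliptic islands \cite{Brown,FGLM} (see \cite{Saadi} for other non-ergodic examples). Moreover, Cantat~\cite{Cantat} proved that the entropy on the complex relative character varieties is the logarithm of the dilatation, but is strictly smaller on those $\SU_2$ relative character varieties which consist of irreducible representations.

The lower bounds available in general are homological; see for instance Fried~\cite{Fried}. Apart from finitely many points, the representations whose image is not dense form a finite union of quotients of tori. A power of a mapping class acts on these tori through the homology of $\Sigma_g$ and of its double covers. However, some pseudo-Anosov classes act trivially on all these homology groups: for $g\geqslant3$ they are found in the normal subgroup coming from the kernel of the Magnus representation~\cite{Suzuki}.

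For $\varphi\in\Mod(\Sigma_g)$, the {\em dilatation} $\lambda(\varphi)$ is the largest stretch factor of a pseudo-Anosov piece in the Nielsen--Thurston decomposition, normalized by $\lambda(\varphi^n)=\lambda(\varphi)^n$. It equals $1$ if there is no such piece. We write $h(F,K)$ for the topological entropy of a homeomorphism $F$ on a compact invariant set~$K$.

Here is our main result.

\begin{theorem}\label{thm:main}
Let $g\geqslant 3$. For every $\varphi\in\Mod(\Sigma_g)$,
\[
\log\lambda(\varphi)\leqslant h\big(\varphi,X(\pi_1\Sigma_g,\SU_2)\big)\leqslant(3g-3)\log\lambda(\varphi).
\]
In particular, the entropy vanishes if and only if a positive power of $\varphi$ is a product of powers of Dehn twists along disjoint curves.
\end{theorem}

\begin{corollary}\label{cor:G}
Let $g\geqslant 3$ and let $G$ be a compact, connected, non-abelian Lie group. Every $\varphi\in\Mod(\Sigma_g)$ acts on $X(\pi_1\Sigma_g,G)$ with entropy at least $\log\lambda(\varphi)$.
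\end{corollary}

The substance of the theorem is the lower bound. It is attained by the classes supported in a one-holed torus, by~\cite{Cantat}. For the homologically trivial classes mentioned above, all the entropy is carried by representations with dense image. The bound also contrasts with McMullen's theorem~\cite{McMullen} that spectral radii on the homology of finite covers may stay bounded away from the dilatation. Our proof does not cover genus two, and it says nothing on the entropy of Goldman's measure.

The proof goes through instanton Floer homology, whose generators are flat connections. The rank of this homology bounds from below the volume of the graph of $\varphi^n$, by a Crofton argument like the one of \c{C}ineli, Ginzburg and G\"urel~\cite{CGG}. Yomdin's theorem then converts volume growth into entropy. The difficulty is to show that the ranks grow, since Euler characteristics see only homological information.

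The closest earlier work is that of Smith~\cite{Smith} on the twisted character variety in genus two. He identified a summand of its Fukaya category with the Fukaya category of the surface, using the description of this variety as an intersection of two quadrics. In higher genus, Daemi and Scaduto~\cite{DaemiScaduto} used instantons to show that the action on the twisted variety is faithful up to symplectic isotopy. In Heegaard Floer theory, Lipshitz, Ozsv\'ath and Thurston~\cite{LOT} recovered the dilatation as a growth rate of ranks, for surfaces with boundary.

The key step here is Proposition~\ref{prop:main}, which recovers geometric intersection numbers on a closed surface from ranks of sutured instanton homology. We first show, using only exact triangles, that in the complement of any non-separating curve these ranks are intersection numbers with some family of loops. This is inspired by the immersed curves of \cite{HKK,HRW}, and the linear algebra goes back to Gelfand and Ponomarev~\cite{GP}. We then compute these numbers by moving in the graph of pants decompositions, with the help of Luo's equations~\cite{Luo}.

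\section{Proof of Theorem~\ref{thm:main}}

Throughout, $g\geqslant 3$, $\Sigma=\Sigma_g$ and $X=X(\pi_1\Sigma,\SU_2)$.

\subsection{Notation and reminders}\label{sec:notation}

A {\em curve} is an isotopy class of essential simple closed curves. We denote by $\tau_\beta$ the Dehn twist along $\beta$, and by $i(\cdot,\cdot)$ the geometric intersection number. We will also use finite families $L$ of {\em loops}, which need not be simple, disjoint or distinct. Two standard facts can be seen on geodesic representatives. If $y$ is an essential properly embedded arc in a surface with boundary, and $\beta$ is a non-peripheral curve, then
\begin{equation}\label{eq:twist}
\lim_{n\to\infty}\tfrac1n\, i(L,\tau_\beta^n y)=i(\beta,y)\,i(L,\beta).
\end{equation}
If a multicurve $m$ is obtained by smoothing all the crossings of two curves $\beta,\beta'$ in minimal position, and discarding trivial components, then
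\begin{equation}\label{eq:smooth}
i(L,m)\leqslant i(L,\beta)+i(L,\beta').
\end{equation}

The number $\log\lambda(\varphi)$ is the exponential growth rate of word lengths in $\pi_1\Sigma$ under iteration of $\varphi$. If it is positive, it is also the growth rate of $i(\alpha,\varphi^n\beta)$ for suitable curves $\alpha,\beta$, with $\alpha$ non-separating. See~\cite{FLP}.

Fix a disc $D\subset\Sigma$ and let $\Sigma^\circ$ be the closure of its complement. We represent $\varphi$ by a diffeomorphism equal to the identity near $D$. It acts smoothly on $\Hom(\pi_1\Sigma^\circ,\SU_2)=\SU_2^{2g}$, commutes with conjugation, and preserves the boundary holonomy $\partial=\prod_{j\leqslant g}[A_j,B_j]$. Hence it acts on $\widetilde X=\partial^{-1}(1)=\Hom(\pi_1\Sigma,\SU_2)$. By Bowen~\cite{Bowen}, a factor map preserves entropy when its fibres are finite, or are the orbits of a compact group commuting with the dynamics. In particular $h(\varphi,\widetilde X)=h(\varphi,X)$.

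A {\em balanced sutured manifold} $(M,\Gamma)$ is a compact, connected, oriented $3$-manifold with non-empty boundary, together with a closed $1$-manifold $\Gamma\subset\partial M$. One requires that $\Gamma$ meets every component of $\partial M$, and divides $\partial M$ into two surfaces $R_+$ and $R_-$ of equal Euler characteristic. It is {\em taut} if $M$ is irreducible and $R_\pm$ are incompressible and minimize the Thurston norm in $H_2(M,\Gamma)$. Kronheimer and Mrowka~\cite[Section~7]{KM10} associate to it a finite dimensional complex vector space, its sutured instanton homology, which is canonical up to scalars~\cite{BS15}. To lighten the notation, we write $\SHI(M,\Gamma)$ for their $\SHI(-M,-\Gamma)$. We use the following properties.

\begin{enumerate}[(F1)]
\item By definition, $\SHI(M,\Gamma)$ is a subspace of the instanton homology $I(Y)_w$ of a closed manifold $Y\supset M$, for the bundle dual to a circle $w$. This circle meets once a closed connected surface $R\subset Y$. Both $w$ and $R$ avoid the interior of $M$, and the data $(Y\smallsetminus\mathrm{int}\,M,R,w)$ can be chosen in terms of $(\partial M,\Gamma)$ alone.
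\item If $M$ is irreducible, then $\SHI(M,\Gamma)\neq0$ if and only if $(M,\Gamma)$ is taut. This combines the adjunction inequality and the non-vanishing theorem of \cite[Section~7]{KM10}.
\item A contact structure on $\partial M\times[0,1]$ with convex boundary, and dividing sets $\Gamma$ and $\Gamma'$, induces a map $\SHI(M,\Gamma)\to\SHI(M,\Gamma')$. Up to non-zero scalars, these maps depend only on isotopy classes and respect composition, and a vertically invariant structure induces the identity \cite{BS16,Li}.
\item Suppose that $\Gamma_1,\Gamma_2,\Gamma_3$ agree outside a disc, and that inside it they are the three ways of joining six boundary points by three parallel arcs. Order them so that each is obtained from the previous one by attaching a bypass along an arc crossing the three strands. Then the three bypass maps form an exact triangle \cite[Section~4]{BS22}.
\end{enumerate}

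We now fix a non-separating curve $\alpha$. Let $M$ be obtained from $\Sigma\times[0,1]$ by attaching a $2$-handle along $\alpha\times\{0\}$. This manifold is irreducible, and its boundary consists of $\Sigma=\Sigma\times\{1\}$ and a surface $\Sigma_\alpha$ of genus $g-1$. Choose a curve $\gamma_0$ which is non-separating in $\Sigma\smallsetminus\alpha$, and let $A_0\subset\Sigma_\alpha$ be an annulus around it. Every compact subsurface $P\subset\Sigma$ with $\chi(P)=-1$ defines a balanced sutured manifold $(M,\Gamma_P)$, by
\[
R_-=P\cup(\Sigma_\alpha\smallsetminus A_0),\qquad R_+=(\Sigma\smallsetminus P)\cup A_0 .
\]
We set
\[
V(P)=\SHI(M,\Gamma_P),\qquad d(P)=\dim V(P).
\]
When $P$ is incompressible, the space of subsurfaces isotopic to it is simply connected (see~\cite{Gramain}). Thus isotopic incompressible subsurfaces have spaces $V(P)$ which are canonically identified, up to scalars.

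\subsection{Volume growth and flat connections}

We begin with the easier half of the theorem.

\begin{observation}\label{obs:upper}
We have $h(\varphi,X)\leqslant(3g-3)\log\lambda(\varphi)$.
\end{observation}

\begin{proof}
It suffices to bound the entropy of each ergodic measure on $\widetilde X$. On the reducible representations, the entropy is that of the linear action on $H^1(\Sigma;\R/\Z)$, which is at most $g\log\lambda(\varphi)$.

At an irreducible $\rho$, the tangent space $T$ of $\SU_2^{2g}$ has the invariant filtration $B^1\subset Z^1\subset T$ by coboundaries and cocycles of $\pi_1\Sigma$. Both $B^1$ and $T/Z^1$ are identified with $\mathfrak{su}_2$, the latter by the differential of $\partial$, and $\varphi$ acts as the identity in these trivializations. By Poincar\'e recurrence, their Lyapunov exponents vanish. The space $Z^1/B^1$ has dimension $6g-6$ and carries an invariant symplectic form, so at most $3g-3$ exponents are positive. The value of a cocycle on an element of $\pi_1\Sigma$ is bounded linearly in its word length, so each exponent is at most $\log\lambda(\varphi)$. We conclude by Ruelle's inequality~\cite{Ruelle}.
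\end{proof}

Let $F$ be a $C^\infty$ diffeomorphism of a closed Riemannian manifold $N$, and let $u\colon N\to[0,\infty)$ be a continuous invariant function which vanishes somewhere. Put $N_\varepsilon=\{u\leqslant\varepsilon\}$, and let $v_n(\varepsilon)$ be the volume of the part of the graph of $F^n$ lying above $N_\varepsilon$.

\begin{observation}\label{obs:yomdin}
We have $\displaystyle\lim_{\varepsilon\to0}\limsup_{n\to\infty}\tfrac1n\log v_n(\varepsilon)\leqslant h(F,N_0)$.
\end{observation}

\begin{proof}
Apply Yomdin's local estimate~\cite{Yomdin} to $\mathrm{id}\times F$ and the diagonal. For every $\eta>0$ there are $r,C>0$ such that, for all $n$, the graph of $F^n$ above any Bowen ball of length $n$ and radius $r$ has volume at most $Ce^{\eta n}$. Covering $N_\varepsilon$ by such balls shows that the growth rate of $v_n(\varepsilon)$ is at most $h(F,N_\varepsilon)$.

By Newhouse~\cite{Newhouse}, the entropy of an $F$-invariant probability measure is an upper semicontinuous function of the measure. As $\varepsilon\to0$, limits of measures supported in $N_\varepsilon$ are supported in $N_0$. The variational principle gives $h(F,N_\varepsilon)\to h(F,N_0)$.
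\end{proof}

The next lemma connects the numbers $d(P)$ to the dynamics. Since $X$ is singular, we count flat connections in a larger, smooth moduli space.

\begin{lemma}\label{lem:count}
For all $P$ and $\varphi$, we have $\displaystyle\limsup_{n\to\infty}\tfrac1n\log d(\varphi^nP)\leqslant h(\varphi,X)$.
\end{lemma}

\begin{proof}
Let $(Y,R,w)$ be given by (F1) for $(M,\Gamma_P)$. In this proof we view $\Sigma=\Sigma^\circ\cup D$ as the surface $\Sigma\times\{\frac12\}\subset Y$. Cutting $Y$ along $\Sigma^\circ$ and regluing by $\varphi^n$, in the appropriate direction, gives a manifold $Y_n$ with
\[
d(\varphi^nP)\leqslant\dim I(Y_n)_w.
\]

{\em A splitting of $Y$.} Cut $Y$ along $R$. Join the handlebody $\Sigma^\circ\times[\frac14,\frac12]$ to a collar of the first copy of $R$ by a $1$-handle avoiding $\Sigma^\circ$. What remains is a connected cobordism to the second copy of $R$. It can be built from $1$-handles, attached away from $\Sigma^\circ$, followed by $2$-handles. Let $\Sigma'$ be the level surface between these two stages. It is connected, contains $\Sigma^\circ$, and is homologous to $R$, so $w\cdot\Sigma'$ is odd. The complement $Z$ of an open collar $\Sigma'\times(-1,1)$ in $Y$ is the union of $R\times[0,1]$ and of $1$-handles. The manifold $Y_n$ is obtained by regluing along $\Sigma'\times\{0\}$ by $\varphi^n$, extended by the identity.

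As usual, a flat connection means a projectively flat connection with fixed determinant on the $\mathrm U_2$-bundle dual to $w$, up to gauge transformations of determinant one. If $g'>g$ is the genus of $\Sigma'$, the flat connections on $\Sigma'$ form the closed symplectic manifold
\[
N=\Big\{(A_j,B_j)\in\SU_2^{2g'}\ ;\ \prod_{j\leqslant g'}[A_j,B_j]=-1\Big\}\Big/\SU_2,
\]
and they are all irreducible. The map $\varphi$ induces a diffeomorphism $F$ of $N$, acting on the first $g$ pairs. It preserves $u=2-\tr\prod_{j\leqslant g}[A_j,B_j]$. The restriction of $F$ to $N_0$ is a factor of the product of $(\varphi,\widetilde X)$ with an identity map, so
\begin{equation}\label{eq:N0}
h(F,N_0)\leqslant h(\varphi,X).
\end{equation}
The flat connections on $Z$ form a bundle over those on $R$, whose fibre is a power of $\SU_2$. Thus they form a closed manifold $\mathcal Z$. It has the same dimension as $N$, and its tangent spaces are the groups $H^1(Z;\Ad\rho)$. Let $r_\pm\colon\mathcal Z\to N$ be the two boundary restrictions.

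{\em Perturbations.} Traces of simple closed curves generate the algebra of trace functions~\cite{GoldmanXia}. Hence there are curves $c_1,\dots,c_k$ on $\Sigma'$ whose trace functions have Hamiltonian vector fields spanning $TN$ at every point. For $s\in\R^k$, let $\Psi_s$ be the composition of their flows at times $s_1,\dots,s_k$. For $t=(t_-,t_+)\in\R^{2k}$, set
\[
\Theta(t,\rho)=\big(\Psi_{t_-}r_-(\rho),\Psi_{t_+}r_+(\rho)\big)\in N\times N.
\]
If $B\subset\R^{2k}$ is a small closed ball centred at $0$, then $\Theta$ is a submersion on $B\times\mathcal Z$.

Place copies of $c_1,\dots,c_k$ at successive levels in each half of the collar. Perturb the Chern--Simons functional of $Y_n$ by the traces of their holonomies, averaged over parallel copies, with coefficients given by $t$. In temporal gauge, the critical point equation on the collar says that the connection is flat on each level, and that its class in $N$ follows the above Hamiltonian flows one after the other. The linearized equation is the linearized flow. See \cite{DS,HeraldKirk}; we normalize signs and constants accordingly.

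Critical points therefore correspond, at most two to one, to the $\rho\in\mathcal Z$ such that $\Theta(t,\rho)$ lies on the graph $G_n$ of $F^n$. The ambiguity is a gluing sign. Since $H^0(\Sigma';\Ad\rho)=0$, restriction to $Z$ embeds the kernel of the Hessian in the space of vectors of $T_\rho\mathcal Z$ whose image under $d\Theta(t,\cdot)$ is tangent to $G_n$. So if $\Theta(t,\cdot)$ is transverse to $G_n$, all critical points are non-degenerate. They are irreducible for every $t$, being flat on $R$. They then generate a complex computing $I(Y_n)_w$, because regularity of trajectories can be achieved without changing the critical points (see \cite[Chapter~5]{Donaldson} and \cite[Section~3]{KM11}). By Sard's theorem, for almost every $t\in B$,
\begin{equation}\label{eq:count}
d(\varphi^nP)\leqslant2\,\#\{\rho\in\mathcal Z\ ;\ \Theta(t,\rho)\in G_n\}.
\end{equation}

{\em Averaging.} The curvature of a critical point is supported near the curves $c_j$, and is bounded there by a constant times $|t|$. Neither these neighbourhoods nor the disc $D$ are affected by the regluing. Hence the holonomy around $\partial D$ is $1+O(|t|)$, uniformly in $n$. Given $\varepsilon>0$, we may thus shrink $B$, independently of $n$, so that $\Theta(B\times\mathcal Z)\cap G_n$ lies above $N_\varepsilon$.

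On finitely many charts covering $B\times\mathcal Z$, the submersion $\Theta$ is a linear projection. It follows that $\vol(\Theta^{-1}G_n)\leqslant Cv_n(\varepsilon)$, with $C$ independent of $n$. The projection $\Theta^{-1}G_n\to B$ is $1$-Lipschitz between manifolds of equal dimension. Integrating \eqref{eq:count} over $B$ gives
\[
\vol(B)\,d(\varphi^nP)\leqslant 2Cv_n(\varepsilon).
\]
The lemma now follows from Observation~\ref{obs:yomdin} and \eqref{eq:N0}.
\end{proof}

\subsection{Exact triangles and loops}

Let $\gamma$ be a non-separating curve, $A$ an annulus around it, and $S$ the closure of $\Sigma\smallsetminus A$. For a properly embedded arc $y$ in $S$, let $P_y$ be the union of $A$ and of a band along $y$. Its Euler characteristic is $-1$.

\begin{lemma}\label{lem:loops}
There is a finite family $L_\gamma$ of loops in $S$ such that $d(P_y)=i(L_\gamma,y)$ for every essential arc $y$ of $S$.
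\end{lemma}

\begin{proof}
Mark one point on each circle of $\partial S$, and consider the triangulations of $S$ with these two vertices. Every essential arc is isotopic to an edge of such a triangulation, and any two triangulations are related by flips~\cite{Hatcher}. For an edge $e$, write $V(e)=V(P_e)$; to draw the bands, we spread the ends of the edges over small intervals of $\partial S$. If $e$ lies in $\partial S$, then $P_e$ is compressible and $V(e)=0$ by (F2).

{\em Local relations.} Consider a triangle with corners $1,2,3$. Write $P_{jk}=P_{kj}$ and $V_{jk}=V_{kj}$ for the subsurfaces and spaces attached to its sides. Truncate its corners and enlarge it slightly into $A$. In the resulting disc, $\partial P_{12},\partial P_{13},\partial P_{23}$ are the three configurations of (F4). We get an exact triangle
\[
V_{12}\longrightarrow V_{13}\longrightarrow V_{23}\longrightarrow V_{12},
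\]
provided corners are numbered according to the appropriate orientation of $\Sigma$, which we fix. Thus there is a map $V_{jk}\to V_{jl}$ whenever $j,k,l$ are in cyclic order. The attaching arc of this bypass crosses the band $jk$ and ends at the corner $l$. Its effect is to cut the band, and to connect to $l$ the half coming from~$j$.

In a quadrilateral with corners $1,2,3,4$, the following statements and their cyclic permutations hold up to non-zero scalars.
\begin{enumerate}[(a)]
\item The composition $V_{12}\to V_{13}\to V_{14}$ is the map $V_{12}\to V_{14}$.
\item The compositions $V_{13}\to V_{14}\to V_{24}$ and $V_{13}\to V_{23}\to V_{24}$ agree.
\item A pair $(v,v')\in V_{14}\times V_{23}$ is the image of an element of $V_{13}$ if and only if $v$ and $v'$ have the same image in $V_{24}$.
\end{enumerate}
Indeed, bypasses along disjoint arcs can be attached in either order, so their maps commute by (F3). For (a), use disjoint arcs from the band $12$ to the corners $3$ and $4$. One order gives $V_{12}\to V_{13}\to V_{14}$. The other gives $V_{12}\to V_{14}$ followed by a trivial bypass, whose contact structure is vertically invariant~\cite{Honda}. For (b), use an arc from the band $13$ to the corner $2$, crossing the band near $1$, and an arc to the corner $4$, crossing it near $3$.

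For (c), rescale so that (b) is an equality, and let $v,v'$ have the same image in $V_{24}$. By (a), $V_{14}\to V_{34}$ factors through $V_{24}$. As $V_{23}\to V_{24}\to V_{34}$ is zero, $v$ maps to zero in $V_{34}$. By exactness $v$ comes from $V_{13}$, and after subtracting we may assume $v=0$. Then $v'$ maps to zero in $V_{24}$, so it comes from $V_{34}$. By (a), $V_{34}\to V_{23}$ factors through $V_{13}$. The element of $V_{13}$ so obtained maps to $(0,v')$, as required.

{\em The loops of a triangulation.} Fix a triangulation. A {\em path} is a sequence of co-oriented edges $e_0,\dots,e_k$ crossed successively, without backtracking, when moving through the triangles. Consecutive spaces $V(e_{j-1}),V(e_j)$ are connected by a map, in one direction or the other. Composing the graphs of these maps, we get a linear relation $E\subset V(e_0)\times V(e_k)$. Let $W^+$ be its projection to $V(e_k)$, and let $W^-=\{v\,;(0,v)\in E\}$. Define the {\em weight} of the path to be $\dim W^+/W^-$.

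This weight is the dimension of the quotient of $E$ by the sum of its intersections with the two factors. It is therefore unchanged by reversing the path. It is also unchanged by rescaling the maps. For $k=0$ it equals $\dim V(e_0)$.

If $e_k$ is an interior edge, the path has two extensions by one step. The next triangle provides a map $p$ out of $V(e_k)$ and a map $q$ into it, with $\ker p=\operatorname{im}q=K$. The weights of the two extensions are the dimensions of
\[
\frac{p(W^+)}{p(W^-)}\cong\frac{W^++K}{W^-+K}
\qquad\text{and}\qquad
\frac{q^{-1}(W^+)}{q^{-1}(W^-)}\cong\frac{W^+\cap K}{W^-\cap K}.
\]
They add up to $\dim W^+/W^-$. By symmetry the same holds at the other end, and paths reaching $\partial S$ have weight zero.

The weights are thus the masses of the cylinders for a finite measure on the space of bi-infinite paths, invariant under shift and reversal. They are integers, so this measure is a finite sum of atoms with integer masses. By shift invariance, the atoms are periodic paths. Each periodic orbit, together with its reverse, defines an unoriented loop with a multiplicity. Let $L$ be the resulting family. As its loops do not backtrack, they are in minimal position with the edges, and $i(L,e)=\dim V(e)$ for every interior edge~$e$.

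{\em Invariance under flips.} Consider the two triangulations of a quadrilateral. They define the same relation, up to a scalar, between the spaces of any two sides: by (a) for adjacent sides, and by (c) for opposite sides. Hence corresponding paths which neither start nor end on a diagonal have the same weight in both triangulations. These weights determine $L$. So $L$ does not depend on the triangulation, and we may take $L_\gamma=L$.
\end{proof}

\subsection{Preliminary observations}

If two disjoint, distinct curves $\gamma,\beta$ are joined by a simple arc $t$ whose interior avoids them, we denote by $P(\gamma,t,\beta)$ the regular neighbourhood of $\gamma\cup t\cup\beta$. When $\gamma$ is non-separating, this pair of pants is $P_y$, where $y$ follows $t$, turns around $\beta$ and comes back along~$t$.

\begin{observation}\label{obs:f}
Let $\beta$ be a curve. The integer $f(\beta)=i(L_\gamma,\beta)$ is the same for all non-separating curves $\gamma\neq\beta$ disjoint from $\beta$. Moreover,
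\begin{equation}\label{eq:fd}
f(\beta)\leqslant d\big(P(\gamma,t,\beta)\big).
\end{equation}
\end{observation}

\begin{proof}
Let $\gamma\neq\gamma'$ be two such curves, and assume first that they are disjoint. Neither of them separates $\Sigma$, so the component of $\Sigma\smallsetminus(\gamma\cup\gamma')$ containing $\beta$ is adjacent to both. In this component, choose an arc $t$ from $\gamma$ to $\gamma'$ with $i(t,\beta)>0$, and let $P=P(\gamma,t,\gamma')$. The arc $y$ describing $P$ relative to $\gamma$ has $i(y,\beta)=2i(t,\beta)$. By Lemma~\ref{lem:loops} and \eqref{eq:twist},
\[
\lim_{n\to\infty}\tfrac1n\,d(\tau_\beta^nP)=2\,i(t,\beta)\,i(L_\gamma,\beta).
\]
The same formula holds with $\gamma'$, whence $i(L_\gamma,\beta)=i(L_{\gamma'},\beta)$.

In general, $\gamma$ and $\gamma'$ are joined by a chain of such curves, each disjoint from the next. If $\beta$ separates, it suffices to pass through a curve on the other side of $\beta$. If not, $\Sigma\smallsetminus\beta$ has genus at least two. Its non-separating curves form a connected graph \cite[Theorem~4.4]{FarbMargalit}, and every other curve is disjoint from one of them.

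Finally, the arc describing $P(\gamma,t,\beta)$ closes up to a loop homotopic to $\beta$. This gives~\eqref{eq:fd}.
\end{proof}

We extend $f$ additively to multicurves. A {\em block} is an incompressible one-holed torus or four-holed sphere $Q\subset\Sigma$. The non-peripheral curves of $Q$ are the vertices of a Farey graph, two of them being adjacent if they meet once (in a torus) or twice (in a sphere).

\begin{observation}\label{obs:smooth}
If $m$ is a smoothing of two curves $\beta,\beta'$ contained in a block, then $f(m)\leqslant f(\beta)+f(\beta')$.
\end{observation}

\begin{proof}
Since $g\geqslant 3$, the complement of the block $Q$ has a component which has positive genus, or is a four-holed sphere. In both cases this component contains a non-peripheral curve $\gamma$ which does not separate $\Sigma$. Then $f=i(L_\gamma,\cdot)$ on all the curves of $Q$, boundary included, and \eqref{eq:smooth} applies.
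\end{proof}

Next we compute $f$ on the curves which are close to $\alpha$.

\begin{observation}\label{obs:seed}
There is an integer $\kappa\geqslant1$ such that $f(\beta)=\kappa\,i(\alpha,\beta)$ whenever $i(\alpha,\beta)=0$, or $\alpha$ and $\beta$ are non-peripheral curves of a common block.
\end{observation}

\begin{proof}
If a subsurface $P$ is disjoint from $\alpha$, then $R_+$ is compressible and $d(P)=0$ by (F2). When $i(\alpha,\beta)=0$, we can choose $P(\gamma,t,\beta)$ disjoint from $\alpha$. So $f(\beta)=0$, by~\eqref{eq:fd}.

Now let $\gamma$ be a non-separating curve of $\Sigma\smallsetminus\alpha$. We have just seen that $L_\gamma$ has zero intersection with $\alpha$, and with the non-peripheral curves of $\Sigma\smallsetminus(\alpha\cup\gamma)$. These curves fill that surface. Hence each loop of $L_\gamma$ is a multiple of $\alpha$ or is peripheral. It follows that $f=\kappa_\gamma\,i(\alpha,\cdot)$ on the curves disjoint from $\gamma$, for some integer $\kappa_\gamma$.

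If two such curves $\gamma,\gamma'$ are disjoint, some curve crosses $\alpha$ and avoids both, so $\kappa_\gamma=\kappa_{\gamma'}$. By connectedness, $\kappa_\gamma=\kappa$ does not depend on $\gamma$. Any pants decomposition containing $\alpha$ contains a suitable $\gamma$: in the dual graph, choose a spanning tree avoiding $\alpha$, and another edge outside this tree. This proves the formula in the blocks around $\alpha$.

It remains to see that $\kappa\neq0$. Let $\beta$ meet $\alpha$ once and avoid $\gamma_0$, and take $P=P(\gamma_0,t,\beta)$ with $t$ disjoint from $\alpha$. The disc bounded by $\alpha$ in $M$ meets $\Gamma_P$ twice. Decomposing along it gives $\Sigma_\alpha\times[0,1]$, with sutures $\partial A_0$ on both boundary components. This sutured manifold is taut. Indeed $R_\pm$ are incompressible, and a surface with the same boundary and relative class as $R_\pm$ closes up, with two annuli, to a surface homologous to $\Sigma_\alpha$, whose norm is $2g-4$. By Gabai's lemma on product discs \cite[Lemma~3.12]{Gabai}, $(M,\Gamma_P)$ is taut. So $d(P)>0$.

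Some $\psi\in\langle\tau_\alpha,\tau_\beta\rangle$ sends $\beta$ to $\alpha$. Then $\psi P$ can be isotoped off $\alpha$, so $d(\psi P)=0$. If $\kappa$ were zero, $L_{\gamma_0}$ would be peripheral, and Lemma~\ref{lem:loops} would give $d(\psi P)=d(P)$, a contradiction.
\end{proof}

\begin{observation}\label{obs:leq}
For every curve $\beta$, we have $f(\beta)\leqslant\kappa\,i(\alpha,\beta)$.
\end{observation}

\begin{proof}
We argue by induction on $i(\alpha,\beta)$, using classical surgeries (compare~\cite{Luo}). Put the curves in minimal position. If they meet at most once, or twice with opposite signs, Observation~\ref{obs:seed} applies. Otherwise, one of the following two cases occurs.

Suppose that two strands of $\beta$, consecutive along $\alpha$, cross it in the same direction. Replace them by two strands crossing each other. This turns $\beta$ into two curves $\beta_1,\beta_2$ meeting once.

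Suppose that three consecutive strands $p_1q_1$, $p_2q_2$, $p_3q_3$ have alternating directions, the points $p_j$ being on one side of $\alpha$ and the $q_j$ on the other. Up to reversing the numbering, the rest of $\beta$ joins $q_1$ to $q_2$, $p_2$ to $p_3$, and $q_3$ to $p_1$. Replace the three strands by $p_1q_3$, $p_2q_1$, $p_3q_2$. This gives two simple closed curves $\beta_1,\beta_2$ meeting twice, whose neighbourhood is a four-holed sphere. Each of its boundary components is homotopic to the union of an arc of $\alpha$ and an arc of $\beta$, and is therefore essential.

In both cases, $\beta$ is a smoothing of two curves $\beta_1,\beta_2$ of a block. They share out the points of $\alpha\cap\beta$, and each receives at least one. Observation~\ref{obs:smooth} and the induction hypothesis give $f(\beta)\leqslant f(\beta_1)+f(\beta_2)\leqslant\kappa\,i(\alpha,\beta)$.
\end{proof}

\subsection{The proof}

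We will deduce the lower bound of Theorem~\ref{thm:main} from the fact that this last inequality is always an equality.

\begin{proposition}\label{prop:main}
For every curve $\beta$, we have $f(\beta)=\kappa\,i(\alpha,\beta)$.
\end{proposition}

Set $\Delta=\kappa\,i(\alpha,\cdot)-f$. This function is non-negative by Observation~\ref{obs:leq}, and the point is that its vanishing propagates.

\begin{lemma}\label{lem:move}
Let $Q$ be a block. If $\Delta$ vanishes on the components of $\partial Q$ and on one non-peripheral curve of $Q$, then it vanishes on all the curves of $Q$.
\end{lemma}

\begin{proof}
Let $\gamma,\beta$ be adjacent in the Farey graph of $Q$, and let $\zeta,\zeta'$ be their two common neighbours. Luo's equations \cite[Theorem~1]{Luo} state that
\begin{equation}\label{eq:luo}
i(\alpha,\zeta)+i(\alpha,\zeta')=\max_m\, i(\alpha,m),
\end{equation}
where $m$ runs over the following multicurves. If $Q$ is a torus with boundary $\delta$, they are $2\gamma$, $2\beta$ and $\delta$. If $Q$ is a sphere with boundary curves $\delta_1,\dots,\delta_4$, they are
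\[
2\gamma,\quad 2\beta,\quad 2\delta_j,\quad \delta_1+\delta_2+\delta_3+\delta_4,
\]
together with those $\gamma+\delta_j+\delta_k$ and $\beta+\delta_j+\delta_k$ which bound a pair of pants in $Q$.

These multicurves are the non-constant monomials in Fricke's expansion of $\tr\,\zeta\cdot\tr\,\zeta'$, so each of them is a smoothing of $\zeta$ and $\zeta'$. By Observation~\ref{obs:smooth}, every $m$ realizing the maximum in \eqref{eq:luo} satisfies
\begin{equation}\label{eq:defect}
\Delta(\zeta)+\Delta(\zeta')\leqslant\Delta(m).
\end{equation}
In particular, if $\Delta$ vanishes at both ends of a Farey edge, it vanishes on the two adjacent triangles, and then everywhere. It is thus enough to find one such edge.

Let $\gamma$ be non-peripheral with $\Delta(\gamma)=0$. By Observation~\ref{obs:seed}, we may assume $\gamma\neq\alpha$. Let $(\beta_n)_{n\in\Z}$ be the neighbours of $\gamma$, in their natural order. Applied to the edge $(\gamma,\beta_n)$, inequality \eqref{eq:defect} gives
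\[
\Delta(\beta_{n-1})+\Delta(\beta_{n+1})\leqslant\Delta(m)\leqslant2\Delta(\beta_n).
\]
A non-negative concave function on $\Z$ is constant, so $\Delta(\beta_n)=c$ for all $n$.

Suppose that $c>0$. Then, for every $n$, the only multicurve realizing the maximum is $2\beta_n$. By \eqref{eq:luo}, the non-negative sequence $i(\alpha,\beta_n)$ is affine, hence constant. This forces $i(\alpha,\gamma)=0$. As $\alpha\neq\gamma$, we may then isotope $\alpha$ so that it meets $Q$ in a possibly empty union of essential arcs disjoint from~$\gamma$.

If $Q$ is a torus, we get $i(\alpha,\delta)=2i(\alpha,\beta_n)$. So $\delta$ also realizes the maximum, a contradiction. If $Q$ is a sphere, say that $\gamma$ separates $\delta_1,\delta_2$ from $\delta_3,\delta_4$, with $i(\alpha,\delta_1)\geqslant i(\alpha,\delta_2)$ and $i(\alpha,\delta_3)\geqslant i(\alpha,\delta_4)$. On the first side of $\gamma$, each arc of $\alpha$ either joins $\delta_1$ to $\delta_2$ and crosses $\beta_n$ once, or joins $\delta_1$ to itself and crosses $\beta_n$ twice. The other side is similar. Hence
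\[
i(\alpha,\beta_n)\leqslant i(\alpha,\delta_1)+i(\alpha,\delta_3).
\]
For $n$ of suitable parity, $\beta_n+\delta_1+\delta_3$ bounds a pair of pants. It then realizes the maximum, again a contradiction. Thus $c=0$, and $(\gamma,\beta_0)$ is the edge we wanted.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
By Observation~\ref{obs:seed}, $\Delta$ vanishes on the curves of any pants decomposition containing $\alpha$. By Lemma~\ref{lem:move}, the vanishing of $\Delta$ on a pants decomposition is preserved under elementary moves. These moves connect all pants decompositions~\cite{HT}, and every curve belongs to one of them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The upper bound is Observation~\ref{obs:upper}. For the lower bound we may assume $\lambda(\varphi)>1$. Choose $\alpha$ and $\beta$, as in Section~\ref{sec:notation}, so that $i(\alpha,\varphi^n\beta)$ has growth rate $\log\lambda(\varphi)$. Let $P=P(\gamma,t,\beta)$, with $\gamma$ non-separating. By \eqref{eq:fd} and Proposition~\ref{prop:main},
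\[
d(\varphi^nP)\geqslant f(\varphi^n\beta)\geqslant i(\alpha,\varphi^n\beta).
\]
Lemma~\ref{lem:count} gives $h(\varphi,X)\geqslant\log\lambda(\varphi)$. The last assertion of the theorem follows from the Nielsen--Thurston classification.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:G}]
There is a homomorphism $\SU_2\to G$ with finite kernel. It induces an equivariant map $\widetilde X\to\Hom(\pi_1\Sigma,G)$ with finite fibres. By Bowen's theorem, its image has entropy $h(\varphi,X)$, while $\Hom(\pi_1\Sigma,G)$ has the same entropy as its quotient $X(\pi_1\Sigma,G)$.
\end{proof}

\end{document}
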